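\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\paths}{\mathcal P}
\newcommand{\pro}{\mathrm{prod}}
\newcommand{\sig}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\demph}[1]{\textbf{#1}}
\newcommand{\Proof}{\paragraph{Proof.}}
\newcommand{\Remark}{\paragraph{Remark.}}
\newcommand{\done}{\hfill$\bullet$\par\medskip}

\begin{document}

\title{\bf The embedding of Artin groups of large type in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Crisp and Paris represented Artin groups by products of Dehn twists, and showed that their representation is faithful on the subgroup generated by the squares of the generators. We show that, if the curves are suitably arranged, such a representation is faithful on the whole group whenever the Artin group is of large type. Thus every Artin group of large type embeds in the mapping class group of a surface with one boundary component. In particular it embeds in the automorphism group of a free group and is left-orderable. The same holds whenever all the irreducible standard parabolic subgroups without infinite labels are of large type.
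\end{abstract}

\section{Introduction}

Fix a finite set $S$ and numbers $m_{s,t}=m_{t,s}\in\{2,3,\dots\}\cup\{\infty\}$, one for each pair of distinct elements of $S$. We call $s$ and $t$ \demph{linked} if $s\neq t$ and $m_{s,t}\geq 3$. These data are recorded by the \demph{Coxeter graph} $\Gamma$, which has vertex set $S$ and an edge labelled $m_{s,t}$ for each linked pair. Writing $\pro(x,y;m)$ for the alternating product $xyx\cdots$ with $m$ factors, the \demph{Artin group} of $\Gamma$ is
\[
A(\Gamma)=\gen{\sig_s\ (s\in S)\mid \pro(\sig_s,\sig_t;m_{s,t})=\pro(\sig_t,\sig_s;m_{s,t})\text{ if }m_{s,t}<\infty}\,.
\]
Following Appel and Schupp \cite{AS}, we say that $\Gamma$ and $A(\Gamma)$ are of \demph{large type} if no $m_{s,t}$ equals $2$. More generally, we call $\Gamma$ \demph{locally large} if
\begin{equation}\tag{$*$}
3\leq m_{r,s}<\infty,\quad 3\leq m_{s,t}<\infty,\quad r\neq t\qquad\Longrightarrow\qquad m_{r,t}\neq 2\,.
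\end{equation}
Equivalently, every connected full subgraph of $\Gamma$ without infinite labels is of large type. Besides the groups of large type, this class contains the right-angled groups, the triangle-free groups, and the groups of ``sufficiently large type'' of Holt and Rees \cite{HR}.

Dehn twists about curves which meet at most once satisfy Artin relations, and it is an old problem to decide which Artin groups can be realized inside mapping class groups. The problem goes back to the work of Perron and Vannier \cite{PV}, Labru\`ere \cite{La} and Wajnryb \cite{Wa} on geometric monodromy. We solve it for the groups of large type.

\begin{thm}\label{main}
Let $\Gamma$ be a locally large Coxeter graph, for instance one of large type. Then $A(\Gamma)$ embeds in the mapping class group of a compact connected oriented surface with one boundary component. The embedding sends each $\sig_s$ to a product of Dehn twists about disjoint curves.
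\end{thm}

\begin{corollary}\label{props}
If $\Gamma$ is locally large, then $A(\Gamma)$ embeds in the automorphism group of a free group of finite rank, is left-orderable, has finite asymptotic dimension, and embeds in a finitely presented simple group.
\end{corollary}

When the labels are $2$, $3$ and $\infty$, one curve for each generator is enough, and the order of the intersection points along the curves does not matter.

\begin{corollary}\label{twists}
Let $a_1,\dots,a_n$ be simple closed curves on an oriented surface, meeting transversally and without triple points, and let $F$ be a regular neighbourhood of their union. Suppose that no $a_i$ meets each of two disjoint curves of the family in exactly one point. Then the Dehn twists about the $a_i$ generate, in the mapping class group of $F$, the Artin group in which $m_{i,j}$ is $2$, $3$ or $\infty$ according as $|a_i\cap a_j|$ is $0$, $1$ or at least $2$.
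\end{corollary}

For example, if the $n$ curves pairwise meet once, then all relations among the twists follow from the braid relations.

Embeddings were previously known in several special cases. They were obtained by Birman and Hilden \cite{BH} and Perron and Vannier \cite{PV} for the types $A_n$ and $D_n$, and hence for the groups which embed in these by folding \cite{Cr}. The affine types $\widetilde A_n$ and $\widetilde C_n$ embed in braid groups (see \cite{CC}), and Ryffel \cite{Ry} determined the groups generated by the twists about a circuit of curves. Right-angled groups embed by Crisp and Paris \cite{CP}; see also Koberda \cite{Ko}. In the other direction, Labru\`ere \cite{La} showed that the representation attached to a system of chords in a disc is in general not faithful, and Wajnryb \cite{Wa} found a kernel in the types $E_6$, $E_7$ and $E_8$. Jankiewicz and Schreve \cite{JS} used these representations to study powers of central elements of parabolic subgroups, and met further kernel elements in the types $E_7$ and $E_8$. Among the groups of large type with at least three generators and no infinite label, the only one for which we know of an earlier embedding is that of type $\widetilde A_2$. We do not use the recently announced general theorems on Artin groups \cite{O1,O2}. Nor do we decide whether every Artin group embeds: the type $E_6$, for example, is outside the scope of our argument.

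The method is that of Crisp and Paris's solution of the Tits conjecture \cite{CP}. They unfold $\Gamma$ to a graph of small type, plumb annuli along it, and let the twists act on a free groupoid. A squared twist leaves a square in the normal form of a path, and they follow these squares through a reduced expression, by induction on its length. We keep this scheme, but a single twist need not leave a square. We follow instead a smaller trace, namely two consecutive edges of a path which pass straight over a curve. We call this a bridge. A twist about the lower curve turns a bridge into a loop, and the loop contains bridges over the neighbouring curves. The difficulty is with subwords in two letters, where the braid relations intervene.

Section \ref{S2} describes the surfaces, and Section \ref{S3} the action on paths. In Sections \ref{S4} and \ref{S5} we show that a subword in two letters produces all the bridges that could be needed next, unless it can be rewritten in one particular short form. This depends on a condition on the order of the crossings along each curve. The induction is carried out in Section \ref{S6}.

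\section{Coloured systems of curves}\label{S2}

Surfaces are compact and oriented, with boundary in each component. The \demph{mapping class group} $\M(F)$ consists of the isotopy classes of homeomorphisms of $F$ fixing the boundary pointwise. Our Dehn twists turn to the left. Thus, when a path crosses an oriented curve $c$ from the left of $c$ to its right, the twist about $c$ inserts a copy of $c$ in the path; for a crossing from right to left it inserts $c^{-1}$.

A \demph{chain} is a sequence of simple closed curves $c_1,\dots,c_{m-1}$ such that $c_j$ and $c_{j+1}$ cross in a single point $q_j$, and the curves are otherwise disjoint. The twists $\tau_j$ about the $c_j$ satisfy the relations of the braid group on $m$ strings. Hence the following holds, by \cite[Lemma 5.8]{BS}.

\begin{prop}\label{chain}
Let $\tau'$ and $\tau''$ be the products of the $\tau_j$ over the odd and the even indices $j$ respectively. Then
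\[
\pro(\tau',\tau'';m)=\pro(\tau'',\tau';m)=\tau_1(\tau_2\tau_1)\cdots(\tau_{m-1}\cdots\tau_1)\,.
\]
\end{prop}

Let $\Gamma$ be any Coxeter graph. Consider a finite family of simple closed curves in a surface $F$, meeting transversally and without triple points, such that $F$ is a regular neighbourhood of their union $G$. Suppose that each curve has a \demph{colour} in $S$ and that every colour is used. We call this a \demph{curve system} of type $\Gamma$ if the following hold.
\begin{description}
\item{(C1)} Two distinct curves are disjoint unless their colours are linked.
\item{(C2)} If $m_{s,t}=\infty$, then each $s$-curve has at least two points on $t$-curves.
\item{(C3)} If $3\leq m=m_{s,t}<\infty$, then each component of the union of the $s$-curves and the $t$-curves is a chain $c_1,\dots,c_{m-1}$. This chain can be numbered and oriented so that $c_{j+1}$ crosses $c_j$ from right to left for every $j$, and so that, for $1<j<m-1$, the arc of $c_j$ running from $q_{j-1}$ to $q_j$ has no crossing in its interior.
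\end{description}
We fix such a numbering and orientation for each chain, and call the arcs named in (C3) its \demph{short arcs}. For $1<j<m-1$, the other arc of $c_j$, from $q_j$ to $q_{j-1}$, is called \demph{long}. The curves $c_1$ and $c_{m-1}$, regarded as loops at $q_1$ and $q_{m-2}$, are also long arcs. So every crossing of $c_j$ with a curve outside the chain lies in the interior of its long arc. Note also that, if $s$ and $t$ are linked, every $s$-curve meets a $t$-curve.

\begin{prop}\label{exist}
Every Coxeter graph $\Gamma$ admits a curve system. For every curve system of type $\Gamma$ there is a homomorphism $A(\Gamma)\to\M(F)$ sending $\sig_s$ to the product of the twists about the $s$-curves.
\end{prop}

\Proof
The pattern of intersections is the unfolding of \cite[Section 6]{CP}. Let $N$ be a common multiple of the finite numbers $m_{s,t}-1$, and take $N$ oriented circles of each colour. If $3\leq m_{s,t}<\infty$, arrange the $2N$ circles of colours $s$ and $t$ in sequences of length $m_{s,t}-1$ with alternating colours, half of the sequences beginning with each colour. These will be the chains. If $m_{s,t}=\infty$, pair off the $s$-circles with the $t$-circles, each pair being required to cross twice.

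On each circle mark a point for each required crossing. If the circle is an inner term $c_j$ of a sequence, place the point for $c_{j+1}$ immediately after the point for $c_{j-1}$. Thicken the circles to annuli and plumb them at the marked points. The sign of each plumbing can be chosen freely, and each crossing belongs to at most one chain, so (C3) can be achieved for all chains at once.

The relations of $A(\Gamma)$ hold in $\M(F)$ by (C1) and by Proposition \ref{chain}, applied to each chain.
\done

\section{The action on reduced paths}\label{S3}

Fix a curve system. A \demph{test arc} is an oriented arc $b$ running across one of the bands of $F$, from boundary to boundary, and meeting $G$ in a single point which is neither a crossing nor on a short arc. The short arcs lying on a given curve are disjoint, so every curve is met by some test arc.

Fix a test arc $b$. The component of $G\cup b$ containing $b$ is a graph, whose vertices are the crossings (including $b\cap G$) and the two ends of $b$. Each edge inherits the colour of its curve, and we give the two edges of $b$ a new colour $0$. An edge path is \demph{reduced} if it never follows an edge by its inverse. Let $\paths$ be the set of reduced paths from the initial point of $b$ to its terminal point. As $F$ deformation retracts onto $G\cup b$, each homotopy class of paths in $F$ with these endpoints contains exactly one element of $\paths$. Therefore $\M(F)$ acts on $\paths$, and so does $A(\Gamma)$.

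Let $X\subseteq S$, and let $G_X$ be the union of the curves with colour in $X$. Each $\gamma\in\paths$ can be written uniquely as
\[
\gamma=e_0\,\omega_1\,e_1\cdots\omega_r\,e_r\,,
\]
where the $e_k$ are edges with colours outside $X$, and each $\omega_k$ is constant or is a path in $G_X$. The next lemma says that the generators in $X$ act on the pieces $\omega_k$ separately.

\begin{lemma}\label{frame}
Let $h$ be a product of generators $\sig_x^{\pm1}$ with $x\in X$. Then
\[
h(\gamma)=e_0\,\omega'_1\,e_1\cdots\omega'_r\,e_r\,,
\]
where $\omega_k'$ is as follows. If $\omega_k$ is a vertex outside $G_X$, then $\omega'_k=\omega_k$. Otherwise $\omega'_k$ is the reduced path in $G_X$ obtained by applying $h$ to the passage of $e_{k-1}\omega_ke_k$ through a thin neighbourhood of $G_X$.
\end{lemma}

\Proof
Represent $h$ by a homeomorphism supported in that neighbourhood. It fixes the endpoints of each passage, so the displayed path is homotopic to $h(\gamma)$. It is reduced unless some $\omega'_k$ is constant and $e_k=e_{k-1}^{-1}$. In that case the image of the $k$-th passage is a null-homotopic loop, and hence so is the passage itself. Then $\omega_k$ is constant, which contradicts the fact that $\gamma$ is reduced.
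\done

Let $s\in S$ and $u\in S\cup\{0\}$ be distinct. A \demph{$u$-bridge over $s$} in $\gamma$ is a pair of consecutive edges of $\gamma$, both of colour $u$, such that the vertex between them lies on an $s$-curve. Since $\gamma$ is reduced, it passes straight across the $s$-curve at this vertex. A bridge can exist only if $u=0$ or $u$ is linked to $s$.

\begin{prop}\label{one}
Suppose that $\gamma\in\paths$ has a $u$-bridge over $s$, and let $a\in\Z\setminus\{0\}$.
\begin{description}
\item{(i)} If $t\in S\setminus\{u,s\}$, then $\sig_t^a(\gamma)$ has a $u$-bridge over $s$.
\item{(ii)} The path $\sig_s^a(\gamma)$ has an edge of colour $s$. It has an $s$-bridge over $t$ for every $t$ linked to $s$ such that $t\neq u$ or $m_{s,t}=\infty$.
\end{description}
\end{prop}

\Proof
Let $p$ be the middle vertex of the bridge, and $c$ the $s$-curve through $p$. In (i), no $t$-curve contains $p$, so Lemma \ref{frame} applies with $X=\{t\}$. In (ii), Lemma \ref{frame} with $X=\{s\}$ shows that the loop $c^{\pm a}$, based at $p$, is inserted between the two edges. This loop passes straight through every vertex of $c$ other than $p$. One of these vertices lies on a $t$-curve, by (C2) and (C3).
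\done

\section{Dihedral Artin groups and Hecke groups}\label{S4}

In this section and the next, $m\geq3$ is an integer and
\[
B=\gen{\sig_s,\sig_t\mid\pro(\sig_s,\sig_t;m)=\pro(\sig_t,\sig_s;m)}\,.
\]
Put $\Delta=\pro(\sig_s,\sig_t;m)$. Let $Z$ be the central subgroup generated by $\Delta$ if $m$ is even, and by $\Delta^2$ if $m$ is odd.

Write $[k]=\sin(k\pi/m)/\sin(\pi/m)$ and $\mu=[2]=2\cos(\pi/m)$, so that $1\leq\mu<2$ and $[k-1]+[k+1]=\mu[k]$. Let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\R^2$, and put
\[
T=\begin{pmatrix}1&\mu\\0&1\end{pmatrix},\qquad R=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
We use a classical theorem of Hecke \cite{He}: \emph{the subgroup $H$ of $\mathrm{PSL}_2(\R)$ generated by $T$ and $R$ has presentation $\gen{T,R\mid R^2=(TR)^m=1}$, and the stabilizer in $H$ of the line $\R\mathbf e_1$ is generated by $T$.}

In $\mathrm{SL}_2(\R)$ one has $R^2=(TR)^m=-I$. It follows that there is a homomorphism $\rho:B\to\mathrm{SL}_2(\R)$ with $\rho(\sig_s)=T$ and $\rho(\sig_t)=RTR^{-1}$. Explicitly,
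\[
\rho(\sig_s)(\alpha,\beta)=(\alpha+\mu\beta,\beta)\,,\qquad\rho(\sig_t)(\alpha,\beta)=(\alpha,\beta-\mu\alpha)\,.
\]
This is the representation which arises in Thurston's construction for a chain of curves; see \cite{Th,Le}.

\begin{lemma}\label{hecke}
Let $h\in B$ and write $\rho(h)\mathbf e_2=(\alpha,\beta)$.
\begin{description}
\item{(i)} If $\beta=1$, then $h\in\gen{\sig_s}\,z\,\gen{\sig_t}$ for some $z\in Z$.
\item{(ii)} If $\alpha\in\{0,\pm\mu\}$, then $h\in\gen{\sig_t}\,z\sig_s^{\ep}\,\gen{\sig_t}$ for some $z\in Z$ and $\ep\in\{0,\pm1\}$.
\end{description}
\end{lemma}

\Proof
Extend $B$ by an involution $\iota$ which exchanges $\sig_s$ and $\sig_t$. The extension has presentation $\gen{\sig_s,\iota\mid\iota^2=1,\ (\sig_s\iota)^m=(\iota\sig_s)^m}$. The element $(\sig_s\iota)^m=\Delta\iota^m$ is central in it, and the quotient by this element is $H$. So the kernel of $B\to H$ is $Z$. By Hecke's theorem the stabilizer of $\R\mathbf e_2$ in $H$ is generated by $\rho(\sig_t)$. Hence
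\begin{equation}\label{zero}
\alpha=0\quad\Longrightarrow\quad h\in Z\gen{\sig_t}\,.
\end{equation}

Next, each element of $H$ is a product of matrices
\[
(TR)^kR^{-1}=\begin{pmatrix}[k]&[k+1]\\ {}[k-1]&[k]\end{pmatrix},\qquad 1\leq k\leq m-1\,,
\]
possibly multiplied by $R$ on either side. The set $E=\{0,1\}\cup[\mu,\infty)$ contains the entries of these matrices, and is closed under sums and products. So all entries of all matrices in $\rho(B)$ lie in $\pm E$.

(i) After multiplying $h$ on the left by a power of $\sig_s$, we have $|\alpha|\leq\mu/2<1$. Then $\alpha=0$, and (\ref{zero}) applies.

(ii) By (\ref{zero}) we may suppose that $\alpha=\pm\mu$. Multiplying $h$ on the left by powers of $\sig_t$ changes $\beta$ by multiples of $\mu^2$. If $m=3$, then $\mu=1$ and $\beta\in\Z$, so we can arrange that $\beta=1$. If $m\geq4$, we can arrange that $|\beta|\leq\mu^2/2<\mu$, so that $\beta\in\{0,\pm1\}$. Here $\beta\neq0$, since otherwise $\rho(h)$ would have an entry $\pm1/\mu\notin\pm E$. In all cases, then, $\beta=\pm1$. Multiplying on the left by $\sig_s$ or $\sig_s^{-1}$ now makes $\alpha=0$, and (\ref{zero}) applies.
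\done

\section{The dihedral case}\label{S5}

Suppose that the curve system consists of a single chain $c_1,\dots,c_{m-1}$, with colours $s$ and $t$. Let the test arc $b$ cross $c_i$, from left to right, at a point $p$. We name the colours so that $c_j$ has colour $s$ when $j\equiv i\pmod2$. For $h\in B$, the reduced path $h(b)$ consists of the two edges of $b$ with a reduced loop $\omega(h)$, based at $p$, between them. The aim of this section is the following.

\begin{prop}\label{dihedral}
If $h\notin\gen{\sig_t}\gen{\sig_s}\gen{\sig_t}$, then $\omega(h)$ runs through the whole of some long arc of colour $s$, and through the whole of some long arc of colour $t$.
\end{prop}

We first translate this into a statement about words. Let $L$ be the segment formed by the short arcs (if $m=3$, the point $q_1$). Collapsing $L$ turns $G$ into a rose whose petals $x_1,\dots,x_{m-1}$ are the oriented long arcs, and it keeps reduced paths reduced. Thus the $x_j$ are a free basis of $\pi_1(F)$. We put $x_0=x_m=1$.

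By (C3), the segment $L$ turns left at each of its vertices, and no edge leaves it on the left. So there is a disc $U\subset F\setminus G$ running along the left of $L$, which contains, at each $q_j$, a point of the corner between the incoming branch of $c_j$ and the outgoing branch of $c_{j+1}$. We use $U$ as a basepoint, and support the twists away from it. Consider the following paths, in which curves with index $0$ or $m$ are to be ignored.
\begin{description}
\item{$\bullet$} The loop $x_j$ is represented by the left-hand parallel of $c_j$. It crosses first $c_{j+1}$, from left to right, and then $c_{j-1}$, from right to left.
\item{$\bullet$} The path $\lambda$ starts at the initial point of $b$ and follows the left side of $c_i$ forwards to $U$. It crosses only $c_{i-1}$, from right to left.
\item{$\bullet$} The path $\lambda'$ leaves $U$, crosses $c_i$, and follows the right side of $c_i$ forwards to the terminal point of $b$. It crosses $c_i$ and then $c_{i+1}$, both from left to right.
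\end{description}
All of these crossings occur next to $L$. The twists therefore act by
\begin{equation}\label{action}
\begin{gathered}
\tau_j(x_{j-1})=x_jx_{j-1}\,,\qquad\tau_j(x_{j+1})=x_{j+1}x_j^{-1}\,,\\
\tau_{i-1}(\lambda)=\lambda x_{i-1}^{-1}\,,\qquad\tau_i(\lambda')=x_i\lambda'\,,\qquad\tau_{i+1}(\lambda')=x_{i+1}\lambda'\,,
\end{gathered}
\end{equation}
where the first line concerns only the basis elements $x_1,\dots,x_{m-1}$. In all other cases the twists fix these paths. Define a reduced word $\kappa(h)$ in the $x_j$ by
\[
h(b)=\lambda\,\kappa(h)\,\lambda'\,.
\]
Then $\kappa(1)=x_i^{-1}$, and (\ref{action}) gives
\begin{equation}\label{rec}
\kappa(\sig_sh)=\sig_s(\kappa(h))\,x_i\,,\qquad\kappa(\sig_th)=x_{i-1}^{-1}\,\sig_t(\kappa(h))\,x_{i+1}\,.
\end{equation}

Cut $x_i$ at $p$, so that $x_i=x'x''$. In the rose, $\omega(h)$ is the reduction of $x''\kappa(h)x'$. Call a letter of $\kappa(h)$ \demph{visible} unless it is a first or last letter equal to $x_i^{-1}$, and give $x_j^{\pm1}$ the colour of $c_j$. The visible letters correspond exactly to the complete runs of $\omega(h)$ through long arcs. So we must find visible letters of both colours.

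The twist $\sig_t$ fixes $b$, so $\kappa(h\sig_t)=\kappa(h)$. Moreover, a long arc of one colour has no crossing with the other colour in its interior. Hence, by Lemma \ref{frame}:
\begin{equation}\label{inv}
\parbox{0.85\textwidth}{whether $\kappa(h)$ has a $t$-letter depends only on $\gen{\sig_s}h\gen{\sig_t}$, and whether it has a visible $s$-letter depends only on $\gen{\sig_t}h\gen{\sig_t}$.}
\end{equation}

The next lemma finds the required letters for most $h$ by abelianizing. Define a homomorphism $\varphi:\pi_1(F)\to\R^2$ by
\[
\varphi(x_j)=\frac{[j]}{[i]}\,R^{\,i-j}\mathbf e_1\,.
\]
It sends the $s$-letters into $\R\mathbf e_1$, the $t$-letters into $\R\mathbf e_2$, and $x_i$ to $\mathbf e_1$.

\begin{lemma}\label{abel}
For all $h\in B$ we have $\rho(h)\mathbf e_2=\mathbf e_2+\mu\,\varphi(\kappa(h)x_i)$.
\end{lemma}

\Proof
Since $[0]=[m]=0$ and $[j-1]+[j+1]=\mu[j]$, we have
\[
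\varphi(x_{j+1})-\varphi(x_{j-1})=-\mu R\,\varphi(x_j)\qquad(1\leq j\leq m-1)\,.
\]
With (\ref{action}), this gives $\varphi\circ\sig_s=\rho(\sig_s)\circ\varphi$ and $\varphi\circ\sig_t=\rho(\sig_t)\circ\varphi$. Put $w(h)=\varphi(\kappa(h)x_i)$. Then (\ref{rec}) gives
\[
w(\sig_sh)=\rho(\sig_s)w(h)+\mathbf e_1\,,\qquad w(\sig_th)=\rho(\sig_t)w(h)\,.
\]
So the map $h\mapsto\mathbf e_2+\mu w(h)$ is equivariant. Its value at $h=1$ is $\mathbf e_2$.
\done

The abelianization does not detect the centre of $B$, which we now treat directly.

\begin{lemma}\label{centre}
Let $z\in Z\setminus\{1\}$ and $\ep\in\{0,\pm1\}$.
\begin{description}
\item{(i)} The word $\kappa(z)$ has a $t$-letter.
\item{(ii)} The word $\kappa(z\sig_s^\ep)$ has a visible $s$-letter, unless $z\sig_s^\ep\in\gen{\sig_t}\gen{\sig_s}\gen{\sig_t}$.
\end{description}
\end{lemma}

\Proof
Reverse the orientation of $F$, the orientation of every curve, and the numbering of the chain. This preserves (C3) and the long arcs, and replaces each twist by its inverse. As $i$ is arbitrary, we may therefore suppose that $z=\Delta^{-r}$ with $r>0$, where $r$ is even if $m$ is odd.

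We use the hyperelliptic description of the action, as in \cite{BH,PV}. Identify $\pi_1(F)$ with the subgroup of words of even length in
\[
Y=\gen{y_1,\dots,y_m\mid y_1^2=\dots=y_m^2=1}
\]
by putting $x_j=y_{j+1}y_j$. Cut a reduced word of even length in $Y$ into consecutive \demph{pairs}, and expand each pair by
\[
y_ky_l=x_{k-1}x_{k-2}\cdots x_l\quad(k>l)\,,\qquad y_ky_l=x_k^{-1}x_{k+1}^{-1}\cdots x_{l-1}^{-1}\quad(k<l)\,.
\]
The result is a reduced word in the $x_j$, because the expansions of $y_ky_l$ and $y_{k'}y_{l'}$ can cancel only if $l=k'$.

The action of $\tau_j$ extends to $Y$ by $y_j\mapsto y_{j+1}$ and $y_{j+1}\mapsto y_{j+1}y_jy_{j+1}$, the other generators being fixed. Put $P_j=y_1\cdots y_j$ and $D=P_m$. Then $\tau_j$ fixes $P_k$ for $k\neq j$. The elements $P_{i-1}$ and $y_{i+1}$ transform exactly as $\lambda$ and $\lambda'$ do in (\ref{action}), and $P_{i-1}x_i^{-1}y_{i+1}=P_i$. Hence
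\[
\kappa(h)=P_{i-1}^{-1}\,h(P_i)\,y_{i+1}\,.
\]

The automorphism $\tau_{m-1}\cdots\tau_1$ sends $P_j$ to $P_{j-1}y_m$. By Proposition \ref{chain} and induction on $m$, it follows that $\Delta(P_j)=P_{m-j}^{-1}D$. So $\Delta^{-1}(P_j)=DP_{m-j}^{-1}$, and $\Delta^{-2}(w)=DwD^{-1}$ for all $w\in Y$. Write $\theta_j=\tau_j^\ep(y_j)$, which is $y_j$, $y_{j+1}$ or $y_jy_{j+1}y_j$ according as $\ep$ is $0$, $1$ or $-1$. Using $\sig_s^\ep(P_i)=\tau_i^\ep(P_i)$ and $\Delta^{-1}\tau_i=\tau_{m-i}\Delta^{-1}$, we obtain
\[
\kappa(\Delta^{-r}\sig_s^\ep)=
\begin{cases}
(y_i\cdots y_m)\,D^{k-1}\,(y_1\cdots y_{i-1})\,\theta_i\,D^{-k}\,y_{i+1}&\text{if }r=2k,\\[2pt]
(y_i\cdots y_m)\,D^{k}\,\theta_{m-i}\,(y_{m-i-1}\cdots y_1)\,D^{-k}\,y_{i+1}&\text{if }r=2k+1.
\end{cases}
\]
These words are reduced, except when the factor $\theta$ equals $y_m$. In that case $\ep=1$, and exactly one subword $y_my_m$ cancels.

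(i) Here $\ep=0$. If $i\geq2$, the last pair is $y_1y_{i+1}$, which contains $x_{i-1}^{-1}$. If $i=1$ and $r$ is even, the word contains $y_my_1y_m$. So $y_my_1$ or $y_1y_m$ is a pair, and both involve $x_2$. If $i=1$ and $r$ is odd, then $m$ is even and the word begins with $D^{k+1}y_{m-1}y_{m-2}$. So $y_{m-1}y_{m-2}=x_{m-2}$ is a pair. In each case we have found a $t$-letter.

(ii) We may exclude $(m,r,\ep)=(3,2,1)$ and $(4,1,1)$, since $z\sig_s^\ep$ is then $\sig_t^{-2}\sig_s^{-1}\sig_t^{-2}$ and $\sig_t^{-1}\sig_s^{-1}\sig_t^{-1}$ respectively. In particular, if $r=\ep=1$, then $m\geq6$. The following cases are exhaustive.
\begin{description}
\item{$\bullet$} $i\geq3$. The last pair is $y_1y_{i+1}$, except when $r=\ep=1$ and $i=m-1$, in which case it is $y_2y_m$. Either way it contains $x_{i-2}^{-1}$.
\item{$\bullet$} $i\leq2$ and $i\leq m-3$. The second pair is $y_{i+2}y_{i+3}=x_{i+2}^{-1}$.
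\item{$\bullet$} $(m,i)=(3,1)$. The second pair is $y_3y_1$, which contains $x_1$.
\item{$\bullet$} $(m,i)=(3,2)$. The third pair is $y_3y_1$ or $y_3y_2$, which contains $x_2$.
\item{$\bullet$} $(m,i)=(4,2)$. The second pair is $y_4y_1$ or $y_4y_2$, which contains $x_2$.
\end{description}
The letter found has colour $s$ and is different from $x_i^{-1}$, so it is visible.
\done

\paragraph{Proof of Proposition \ref{dihedral}.}
Write $\rho(h)\mathbf e_2=(\alpha,\beta)$. Suppose that $\kappa(h)$ has no $t$-letter. Then $\beta=1$ by Lemma \ref{abel}, so $h\in\gen{\sig_s}z\gen{\sig_t}$ for some $z\in Z$, by Lemma \ref{hecke}. By (\ref{inv}) and Lemma \ref{centre}(i) we have $z=1$, contrary to the hypothesis.

Suppose that $\kappa(h)$ has no visible $s$-letter. Then its $s$-letters are at most two copies of $x_i^{-1}$, so $\alpha\in\{0,\pm\mu\}$ by Lemma \ref{abel}. By Lemma \ref{hecke}, $h\in\gen{\sig_t}z\sig_s^\ep\gen{\sig_t}$ for some $z\in Z$ and $\ep\in\{0,\pm1\}$. By (\ref{inv}) and Lemma \ref{centre}(ii), $z\sig_s^\ep$ lies in $\gen{\sig_t}\gen{\sig_s}\gen{\sig_t}$. Then so does $h$, contrary to the hypothesis.
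\done

\Remark
The loop $\omega(h)$ need not cover a whole curve of each colour. For $m=4$ and $i=2$ one finds $\kappa(\Delta^{-1})=x_2^{-1}x_3x_2x_1^{-1}x_2^{-1}$, and the corresponding loop never enters the short arc of $c_2$. This is why (C3) keeps the other curves away from the short arcs.

\section{The general case}\label{S6}

We return to an arbitrary curve system of type $\Gamma$, with a test arc $b$. The result of the last section takes the following form.

\begin{prop}\label{two}
Suppose that $\gamma\in\paths$ has a $u$-bridge over $s$. Let $t\neq u$ satisfy $3\leq m_{s,t}<\infty$. Let $h\in A(\Gamma)$ be a product of powers of $\sig_s$ and $\sig_t$ which is not in $\gen{\sig_t}\gen{\sig_s}\gen{\sig_t}$. Then $h(\gamma)$ has an edge of colour $s$. Moreover, for each $x\in\{s,t\}$ and each $w\notin\{s,t\}$ linked to $x$, the path $h(\gamma)$ has an $x$-bridge over $w$.
\end{prop}

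\Proof
The middle vertex of the bridge lies on a chain with colours $s$ and $t$. As $u\notin\{s,t\}$, it is in the interior of a long arc of that chain. So, up to orientation, the bridge passes through a neighbourhood of the chain as a test arc. Lift $h$ to an element of the group $B$ with $m=m_{s,t}$; the lift is not in $\gen{\sig_t}\gen{\sig_s}\gen{\sig_t}$. By Lemma \ref{frame} with $X=\{s,t\}$ and Proposition \ref{dihedral}, the path $h(\gamma)$ runs through a long arc of colour $x$ of this chain. The curve carrying that arc meets a $w$-curve, and does so in the interior of the arc.
\done

An \demph{expression} is a sequence $W=(\sig_{s_1}^{a_1},\dots,\sig_{s_\ell}^{a_\ell})$ with all $a_k\neq0$. We list the terms in the order in which they act, so that $W$ represents
\[
[W]=\sig_{s_\ell}^{a_\ell}\cdots\sig_{s_1}^{a_1}\in A(\Gamma)\,.
\]
The $s_k$ are the \demph{letters} of $W$. We call $W$ \demph{minimal} if no expression for $[W]$ has fewer terms. Any string of consecutive terms in a minimal expression is minimal. Between two occurrences of a letter $s$ in a minimal expression there is always a letter linked to $s$, since otherwise two terms could be merged.

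Let $W$ be a nonempty minimal expression, and let $\gamma\in\paths$. We say that $W$ \demph{engages} $\gamma$ if $\gamma$ has a $u$-bridge over $s_1$, for some $u$ satisfying at least one of the following:
\begin{description}
\item{(a)} $u\in S$ and $m_{u,s_1}=\infty$;
\item{(b)} the first letter of $W$ linked to $s_1$, if there is one, is not $u$.
\end{description}

\begin{prop}\label{induct}
Suppose that $\Gamma$ is locally large. If $W$ engages $\gamma$, then $[W](\gamma)$ has an edge with colour in $S$.
\end{prop}

\Proof
We argue by induction on the number $\ell$ of terms. Write $\gamma_k$ for the image of $\gamma$ under the first $k$ terms, and $W_k$ for the expression formed by the terms from the $k$-th onwards. It is enough to find $k\geq2$ such that $W_k$ engages $\gamma_{k-1}$. In doing so we may replace $W$ by any other minimal expression for $[W]$. Put $s=s_1$, and let $u$ be as in the definition.

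\medskip\noindent\emph{Step 1.}
Suppose that no letter of $W$ is linked to $s$. Then $s$ does not occur again. The path $\gamma_1$ has an edge of colour $s$ by Proposition \ref{one}(ii), and this edge survives in $[W](\gamma)$ by Lemma \ref{frame}. This includes the case $\ell=1$.

\medskip\noindent\emph{Step 2.}
Otherwise, let $t=s_j$ be the first letter linked to $s$. Suppose that $j>2$. The letters $s_2,\dots,s_{j-1}$ are neither equal nor linked to $s$, so they differ from $u$. Move the first term past them, to position $j-1$. By Proposition \ref{one}(i), the $u$-bridge over $s$ is still present when this term acts. So, for the new expression, $W_{j-1}$ engages $\gamma_{j-2}$. From now on we suppose that $s_2=t$.

\medskip\noindent\emph{Step 3.}
Since $t\neq u$ or $m_{s,t}=\infty$, the path $\gamma_1$ has an $s$-bridge over $t$, by Proposition \ref{one}(ii). So $W_2$ engages $\gamma_1$, unless $m_{s,t}<\infty$ and the first letter of $W_2$ linked to $t$ is $s$. Suppose that this is the case. Then $t\neq u$.

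Let $r=s_3$, and suppose that $r\neq s$. Then $m_{r,t}=2$, so $m_{r,s}$ is $2$ or $\infty$, by $(*)$. Exchange the second and third terms. If $m_{r,s}=2$, the new expression engages $\gamma$ and Step 2 applies to it. If $m_{r,s}=\infty$, then $\gamma_1$ has an $s$-bridge over $r$ by Proposition \ref{one}(ii), and the new $W_2$ engages $\gamma_1$ by (a). So we may suppose that the first three letters are $s,t,s$.

\medskip\noindent\emph{Step 4.}
Among all minimal expressions for $[W]$, choose one whose initial string of letters from $\{s,t\}$ is as long as possible. Let $k\geq3$ be the length of this string, and $h$ the element it represents.

Suppose that $h\in\gen{\sig_t}\gen{\sig_s}\gen{\sig_t}$. By minimality $k=3$, and we may take the first three letters to be $t,s,t$. As $t\notin\{u,s\}$, the path $\gamma_1$ has a $u$-bridge over $s$, by Proposition \ref{one}(i). Then $W_2$ engages $\gamma_1$ by (b).

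\medskip\noindent\emph{Step 5.}
Otherwise Proposition \ref{two} applies to $\gamma_k=h(\gamma)$. Note that $s$ and $t$ are linked to each other. So, if no later letter is linked to $s$ or to $t$, then $s$ does not occur again, and an edge of colour $s$ survives in $[W](\gamma)$.

If there is such a letter, let $w=s_l$ be the first one with $l>k$. The letters $s_{k+1},\dots,s_{l-1}$ are different from $s$, $t$ and $w$, and the corresponding generators commute with $\sig_s$ and $\sig_t$. By the choice of $k$, therefore, $w\notin\{s,t\}$. By Propositions \ref{two} and \ref{one}(i), the path $\gamma_{l-1}$ has an $x$-bridge over $w$ for each $x\in\{s,t\}$ linked to $w$.

If $m_{x,w}=\infty$ for one such $x$, then $W_l$ engages $\gamma_{l-1}$ by (a). If not, then $w$ is linked to both $s$ and $t$, by $(*)$. So $\gamma_{l-1}$ has both an $s$-bridge and a $t$-bridge over $w$. The first letter of $W_l$ linked to $w$ cannot be both $s$ and $t$. Hence $W_l$ engages $\gamma_{l-1}$ by (b).
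\done

\begin{prop}\label{faithful}
Let $\Gamma$ be locally large, and take any curve system of type $\Gamma$. For each $s\in S$ choose a test arc $b_s$ crossing an $s$-curve. Then every nontrivial element of $A(\Gamma)$ changes the homotopy class of some $b_s$, relative to its endpoints. In particular, $A(\Gamma)\to\M(F)$ is injective.
\end{prop}

\Proof
Let $W$ be a minimal expression for a nontrivial element, and take $b=b_{s_1}$. The path $b$ is a $0$-bridge over $s_1$, and $0$ is not a letter of $W$. So $W$ engages $b$. By Proposition \ref{induct}, the reduced path $[W](b)$ has an edge with colour in $S$, whereas $b$ has none.
\done

\paragraph{Proof of Theorem \ref{main}.}
Take a curve system, which exists by Proposition \ref{exist}, and arcs $b_s$ as above. Attach bands to $\partial F$, away from the ends of the $b_s$, each band joining two distinct boundary components, until only one boundary component remains. The resulting surface $F'$ is connected. Up to homotopy it is obtained from $F$ by attaching arcs, so paths which are not homotopic in $F$ are not homotopic in $F'$. By Proposition \ref{faithful}, the composite $A(\Gamma)\to\M(F)\to\M(F')$ is injective.
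\done

\paragraph{Proof of Corollary \ref{props}.}
All four properties pass to finitely generated subgroups, and they hold for $\M(F')$. Indeed, $\M(F')$ acts faithfully on the free group $\pi_1(F')$, based at a boundary point (see \cite{FM}). The mapping class group of a surface with boundary is left-orderable \cite{RW}. The group $\M(F')$ embeds in the mapping class group of a closed surface \cite{PR}, and the latter has finite asymptotic dimension \cite{BBF}. Finally, the automorphism group of a free group of finite rank embeds in a finitely presented simple group \cite{BFHZ}.
\done

\paragraph{Proof of Corollary \ref{twists}.}
Give each curve its own colour. Every chain then consists of two curves and has no short arcs, so (C1), (C2) and (C3) hold. The hypothesis on the curves is condition $(*)$, and Proposition \ref{faithful} applies.
\done

\begin{thebibliography}{99}

\bibitem{AS} K.\,I. Appel, P.\,E. Schupp, Artin groups and infinite Coxeter groups, \emph{Invent. Math.} 72 (1983).

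\bibitem{BFHZ} J. Belk, F. Fournier-Facio, J. Hyde, M.\,C.\,B. Zaremsky, preprint on Boone--Higman embeddings of $\mathrm{Aut}(F_n)$, arXiv, 2025.

\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{BH} J.\,S. Birman, H.\,M. Hilden, On isotopies of homeomorphisms of Riemann surfaces, \emph{Ann. of Math.} 97 (1973).

\bibitem{BS} E. Brieskorn, K. Saito, Artin-Gruppen und Coxeter-Gruppen, \emph{Invent. Math.} 17 (1972).

\bibitem{CC} R. Charney, J. Crisp, Automorphism groups of some affine and finite type Artin groups, \emph{Math. Res. Lett.} 12 (2005).

\bibitem{Cr} J. Crisp, Injective maps between Artin groups, in \emph{Geometric group theory down under}, de Gruyter, 1999.

\bibitem{CP} J. Crisp, L. Paris, The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group, \emph{Invent. Math.} 145 (2001).

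\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{He} E. Hecke, \"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung, \emph{Math. Ann.} 112 (1936).

\bibitem{HR} D.\,F. Holt, S. Rees, Shortlex automaticity and geodesic regularity in Artin groups, \emph{Groups Complex. Cryptol.} 5 (2013).

\bibitem{JS} K. Jankiewicz, K. Schreve, Right-angled Artin subgroups of Artin groups, arXiv:2010.06046.

\bibitem{Ko} T. Koberda, Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{La} C. Labru\`ere, Generalized braid groups and mapping class groups, \emph{J. Knot Theory Ramifications} 6 (1997).

\bibitem{Le} C.\,J. Leininger, On groups generated by two positive multi-twists: Teichm\"uller curves and Lehmer's number, \emph{Geom. Topol.} 8 (2004).

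\bibitem{O1} OpenAI, Harmonic heights and the Artin $K(\pi,1)$ conjecture, preprint, 2026.

\bibitem{O2} OpenAI, Parabolic intersections in Artin groups, preprint, 2026.

\bibitem{PR} L. Paris, D. Rolfsen, Geometric subgroups of mapping class groups, \emph{J. Reine Angew. Math.} 521 (2000).

\bibitem{PV} B. Perron, J.\,P. Vannier, Groupe de monodromie g\'eom\'etrique des singularit\'es simples, \emph{Math. Ann.} 306 (1996).

\bibitem{RW} C. Rourke, B. Wiest, Order automatic mapping class groups, \emph{Pacific J. Math.} 194 (2000).

\bibitem{Ry} L. Ryffel, Curves intersecting in a circuit pattern, \emph{Topology Appl.} (2023).

\bibitem{Th} W.\,P. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces, \emph{Bull. Amer. Math. Soc.} 19 (1988).

\bibitem{Wa} B. Wajnryb, Artin groups and geometric monodromy, \emph{Invent. Math.} 138 (1999).

\end{thebibliography}

\end{document}
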